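\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\title[Non-genericity of Benjamini--Schramm convergence]{Benjamini--Schramm convergence to hyperbolic space is not generic in dimensions 4 to 22}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\PU}{\mathrm{PU}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
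\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theostar}{Theorem}
\renewcommand*{\thetheostar}{\Alph{theostar}}

\begin{document}

\begin{abstract}
  We answer a question of Weinberger in the negative. In dimensions $4$ to $22$, all but a super-exponentially small proportion of the hyperbolic orbifolds of volume at most $V$ have a thin part which occupies a definite fraction of their volume. The same holds for finite-volume hyperbolic $4$-manifolds, and for complex hyperbolic orbifolds of dimension $2$ and $3$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents


\section{Introduction}

Let $X$ be a symmetric space of non-compact type. For a quotient $M$ of $X$ we write $M_{\le R}$ for the set of points at which the injectivity radius is at most $R$. A sequence of finite-volume quotients $M_i$ converges to $X$ in the sense of Benjamini and Schramm when
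\begin{equation} \label{BS}
  \lim_{i \to +\infty} \frac{\vol((M_i)_{\le R})}{\vol(M_i)} = 0 \quad \text{for every } R > 0.
\end{equation}
This notion comes from \cite{7Sam}, where \eqref{BS} is established for every sequence of pairwise non-conjugate lattices in a simple Lie group of higher rank. In rank one it can fail, for instance along cyclic covers of a fixed manifold. However, Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} proved that it always holds for congruence arithmetic lattices, and it also holds for random hyperbolic surfaces \cite{MP,Monk}.

Weinberger asked whether \eqref{BS} is the generic behaviour in higher dimensions. From now on $X$ is a real hyperbolic space $\HH^d$ with $d \ge 4$, or a complex hyperbolic space $\HH_\CC^n$ with $n \ge 2$. Let $\M_X(V)$ be the set of $X$-orbifolds of volume at most $V$, up to isometry. It is finite by Wang's theorem. We use the formulation of \cite[Question 1.2]{FHR}; see also the survey \cite{Rai}.

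\begin{question}[Weinberger] \label{weinberger}
  Is it true that, for all $R, \eps > 0$, the proportion of $M \in \M_X(V)$ with $\vol(M_{\le R}) > \eps \vol(M)$ tends to $0$ as $V \to +\infty$?
\end{question}

Our main result is that the answer is negative. In a range of dimensions this proportion tends to $1$ for suitable $R$ and $\eps$, and it does so very fast.

\begin{theostar} \label{Main}
  Let $X$ be $\HH^d$ with $4 \le d \le 22$, or $\HH_\CC^2$, or $\HH_\CC^3$. There are $R, \eps, c > 0$ such that for all large $V$
  \[
  \frac{\left| \left\{ M \in \M_X(V) :\: \vol(M_{\le R}) \le \eps \vol(M) \right\} \right|}{|\M_X(V)|} \le V^{-cV}.
  \]
  The same holds if $\M_X(V)$ is replaced by its subset of arithmetic orbifolds, by its subset of manifolds when $X = \HH^4$, or by its subset of compact orbifolds when $X$ is $\HH_\CC^2$ or $\HH_\CC^3$.
\end{theostar}

Manifolds are not assumed to be compact or orientable here. The last two cases show that the phenomenon requires neither torsion nor cusps. In these dimensions the local geometry of congruence orbifolds found in \cite{FHR} is therefore exceptional, even among arithmetic orbifolds.

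Magee and Puder proved that random covers of a closed hyperbolic surface converge to $\HH^2$ \cite[Corollary 1.6]{MP}. Our arguments show that this does not extend to lattices in higher dimensions either.

\begin{theostar} \label{Main_covers}
  Let $X$ be as in Theorem \ref{Main}. There are an arithmetic lattice $\Delta$ and $R, \eps, c > 0$ with the following property. If $q$ is large, $\Gamma$ is a uniformly random subgroup of index $q$ in $\Delta$ and $M = \Gamma \bs X$, then $\vol(M_{\le R}) > \eps \vol(M)$ with probability at least $1 - q^{-cq}$.
\end{theostar}


\subsubsection{The proof of Theorems \ref{Main} and \ref{Main_covers}}

We compare two counts at the scale $V^V$. Since no classification of $X$-orbifolds is available, the upper bound has to be purely geometric. It also has to be sharp enough to be beaten by explicit examples. Let $B(x, r)$ be the closed ball of radius $r$ around $x$. The relevant constant is
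\[
\rho(X) = \limsup_{r \to +\infty} \frac{\vol B(x, r)}{\vol\left( B(x, r) \cap B(y, r) \right)^2}, \qquad \text{where } d_X(x, y) = r.
\]
We normalise the sectional curvature to be $-1$ in the real case and to range over $[-4, -1]$ in the complex case. If $\omega_j$ is the volume of the unit $j$-sphere, then (see Lemma \ref{lune})
\begin{equation} \label{rho_values}
  \rho(\HH^d) = \frac{(d-1)^3\, \omega_{d-1}}{2^{d+1}\, \omega_{d-2}^2}, \qquad \rho(\HH_\CC^2) = \frac 2{\pi^2}, \qquad \rho(\HH_\CC^3) = \frac{27}{128\pi}.
\end{equation}
The following theorem holds in every dimension, and its proof takes up most of the paper.

\begin{theostar} \label{Main_count}
  Let $X$ be $\HH^d$ with $d \ge 4$ or $\HH_\CC^n$ with $n \ge 2$. For every $\sigma > \rho(X)$ there are $R, \eps > 0$ such that for all large $V$
  \[
  \left| \left\{ M \in \M_X(V) :\: \vol(M_{\le R}) \le \eps V \right\} \right| \le V^{\sigma V}.
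  \]
\end{theostar}

The lower bound comes from the next result, in which $\chi$ is the rational Euler characteristic of a group.

\begin{theostar} \label{Main_lattices}
  Let $X$ be as in Theorem \ref{Main}. There is an arithmetic lattice $\Delta$ with a quotient $Q$, which is virtually a non-abelian free group or a closed hyperbolic surface group, such that
  \[
  |\chi(Q)| > \rho(X) \vol(\Delta \bs X).
  \]
  One can take $\Delta$ torsion-free if $X = \HH^4$, and uniform if $X$ is $\HH_\CC^2$ or $\HH_\CC^3$.
\end{theostar}

Let us deduce Theorems \ref{Main} and \ref{Main_covers}. Replacing $Q$ by a subgroup of finite index and $\Delta$ by its preimage does not change the ratio $|\chi(Q)|/v$, where $v = \vol(\Delta \bs X)$. So we may assume that $Q$ is a torsion-free Fuchsian group. It then has $(q!)^{|\chi(Q)| + o(1)}$ subgroups of index $q$ \cite{LS}, and $\Delta$ has at least as many. Choose $\sigma$ with $\rho(X) < \sigma < |\chi(Q)|/v$ and let $R, \eps$ be given by Theorem \ref{Main_count}.

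By Lemma \ref{multiplicity} below, at most $C^q$ subgroups of index $q$ in $\Delta$ give the same orbifold, where $C$ depends only on $\Delta$. So at most $C^q (qv)^{\sigma q v}$ of them satisfy $\vol(M_{\le R}) \le \eps \vol(M)$, which proves Theorem \ref{Main_covers}. Taking $q = \lfloor V/v \rfloor$, the same lemma shows that $\M_X(V)$ contains at least $V^{(|\chi(Q)|/v - o(1))V}$ covers of $\Delta \bs X$. They are arithmetic, and they are manifolds, or compact, if $\Delta \bs X$ is. Comparing with Theorem \ref{Main_count} proves Theorem \ref{Main}.


\subsubsection{Outline of the proof of Theorem \ref{Main_count}}

We first show that an orbifold of volume at most $V$ is essentially determined by a decorated graph of bounded degree with $O(V)$ vertices, drawn on a net in its thick part. When the thin part is small the decorations carry little information. What is expensive is to name the endpoints of the edges, at about $\log V$ bits each.

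Most of these names are redundant. Take a Poisson process of very low intensity on the orbifold, and join two of its points unless a third one is substantially closer to each of them than they are to each other. Nearby points of the process are linked by short paths in this graph. Hence, once it is known, almost every edge of the net can be described by a bounded number of bits. If the thin part is small, then the number of edges of the Poisson graph that we need can be estimated in $X$. As the intensity goes to zero the estimate approaches $\rho(X)$ edges per unit volume, and each of them costs $\log V$ bits.


\subsection{Counting and cost}

Burger, Gelander, Lubotzky and Mozes \cite{BGLM} showed that the number of hyperbolic $d$-manifolds of volume at most $V$ lies between $V^{aV}$ and $V^{bV}$ for some $a, b > 0$. Gelander and Levit \cite{GL} obtained the same for commensurability classes. The upper bound in \cite{BGLM} uses a net in the thick part, and the lower bound uses the free quotients constructed by Lubotzky \cite{Lub}. We follow this scheme, but the constant $b$ that a net gives directly is far too large for our purpose. To deal with torsion we adapt the deformation onto the thick part used by Gelander \cite{Gel} to bound the number of generators of a lattice.

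The principle that a sparse generating graph limits the number of finite models is the inequality between sofic dimension and cost of Dykema, Kerr and Pichot \cite{DKP}. Ab\'ert and Mellick \cite{AM} related the cost of Poisson processes to the rank of lattices. Low-intensity limits were used by Budzinski, Curien and Petri \cite{BCP} to bound Cheeger constants of surfaces, and by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} to prove that in higher rank the number of generators is sublinear in the volume; see also Slutsky \cite{Slu}. The graph we use is a variant of Toussaint's relative neighbourhood graph \cite{Tou}. We use it in place of the Delaunay graph because it has far fewer edges.

In Theorem \ref{Main_lattices}, the $4$-manifold is due to Kolpakov and Slavich \cite{KS}. The complex hyperbolic examples are Deligne--Mostow lattices \cite{DM} with the forgetful maps studied by Deraux \cite{Der}. In the remaining dimensions we map a right-angled Coxeter group onto a free product, as in the lower bounds of Baik, Petri and Raimbault \cite{BPR}.


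\subsection{Further questions}

We do not decide Question \ref{weinberger} for $\HH^d$ with $d \ge 23$ or $\HH_\CC^n$ with $n \ge 4$, nor its analogue for closed manifolds. The bound $22$ may not be the limit of the method. However, the method is unlikely to reach all $d$, since the smallest arithmetic covolume eventually grows very fast \cite{BE}. By \cite{BGLM}, a positive answer to the following question would settle all the real hyperbolic cases.

\begin{question}
  Does Theorem \ref{Main_count} hold for every $\sigma > 0$?
\end{question}


\subsection{Outline of the paper}

Section \ref{s:prelim} sets up notation and contains two preliminary lemmas. In Section \ref{s:thick} we encode an orbifold by a finite diagram. Section \ref{s:lunes} studies the Poisson graph in $X$, and in Section \ref{s:count} we use it to count diagrams and prove Theorem \ref{Main_count}. Theorem \ref{Main_lattices} is proven in Section \ref{s:lattices}.


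\section{Hyperbolic spaces and their lattices} \label{s:prelim}

\subsection{Notation}

Let $G$ be $\PO(d, 1)$ or $\PU(n, 1)$, and let $h = d-1$ or $h = 2n$ be the exponential growth rate of $X$. An $X$-orbifold is a quotient $M = \Gamma \bs X$ by a lattice $\Gamma \subset G$. Two of them are isometric when the lattices are conjugate in $\Isom(X)$. Using conjugacy in $G$ instead would change all counts by a factor at most $2$.

For $\gamma \in G$ we put $d_\gamma(x) = d_X(x, \gamma x)$ and $\ell_\gamma = \inf d_\gamma$. The function $d_\gamma$ is convex, and it is smooth where it is positive. The injectivity radius
\[
\inj(x) = \tfrac 1 2 \min_{\gamma \in \Gamma \setminus \{1\}} d_\gamma(x)
\]
is a $1$-Lipschitz function which descends to $M$. We write $C_X$ for a positive constant which depends only on $X$ and may change from one occurrence to the next.


\subsection{Elements of small displacement}

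\begin{lemma} \label{margulis}
  There are $0 < \mu \le 1$ and an integer $k \ge 2$, depending only on $X$, such that the following holds for every discrete $\Gamma \subset G$ and every $x \in X$.
  \begin{enumerate}
  \item A subgroup of $\Gamma$ generated by elements with $d_\gamma(x) \le \mu$ either is finite, or is infinite and preserves a geodesic, or preserves every horosphere centred at some point $\xi \in \partial X$.
  \item If $g, g' \in \Gamma$ have finite order and both move $x$ by at most $\mu$, then $g^k$ and $(g')^k$ commute.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By the Margulis lemma \cite[\S 8]{BGS}, for $\mu$ small such a subgroup has a nilpotent subgroup of bounded index. The first assertion is then the classification of elementary groups \cite[\S 3]{Bow}. For the second, fixed powers of $g$ and $g'$ generate a nilpotent group, which is finite because it is generated by two torsion elements. By Jordan's theorem this finite group has an abelian subgroup of bounded index.
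\end{proof}


\subsection{Isometric covers}

\begin{lemma} \label{multiplicity}
  For every lattice $\Delta \subset G$ there is $C$ such that, for all $q$, at most $C^q$ subgroups of index $q$ in $\Delta$ are conjugate in $\Isom(X)$ to a given one.
\end{lemma}

\begin{proof}
  Fix a finite generating set $S$ of $\Delta$, and a ball $B$ with centre $o$ which embeds in $\Delta \bs X$. The function $f(x) = d_X(x, \Delta o)$ is $1$-Lipschitz. It is integrable on $\Delta \bs X$, since the volume of a cusp decays exponentially with depth. Let $\Gamma \subset \Delta$ have index $q$, and let $a_1 = 1, \ldots, a_q$ represent $\Gamma \bs \Delta$. For $s \in S$ write $a_i s = \gamma_{i, s} a_j$ with $\gamma_{i, s} \in \Gamma$ and $j = j(i, s)$.

  Suppose that $\Gamma' = g \Gamma g^{-1}$ is another subgroup of index $q$ in $\Delta$. The balls $g a_i B$ embed disjointly in $\Gamma' \bs X$, and the integral of $f$ over $\Gamma' \bs X$ is $O(q)$. Hence $\sum_i f(g a_i o) = O(q)$. Let $b_i o$, with $b_i \in \Delta$, be a point of $\Delta o$ nearest to $g a_i o$, and put
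  \[
  e_{i, s} = b_i^{-1}\, g \gamma_{i, s} g^{-1}\, b_j \in \Delta.
  \]
  Then $d_X(o, e_{i, s} o) \le f(g a_i o) + d_X(o, so) + f(g a_j o)$, so $\sum_{i, s} d_X(o, e_{i, s} o) = O(q)$. The series $\sum_{e \in \Delta} \exp(-(h+1) d_X(o, eo))$ converges, so there are only $\exp(O(q))$ families $(e_{i, s})$ satisfying this bound. The products of the $e_{i, s}$ along the loops based at $1$ in the Schreier graph of $\Gamma$ form the group $b_1^{-1} \Gamma' b_1$. So the family determines $\Gamma'$ up to at most $q$ choices.
\end{proof}


\section{The thick part of an orbifold} \label{s:thick}

In this section $\Gamma \subset G$ is a lattice of covolume at most $V$, and $\Lambda \subset \Gamma$ is the subgroup of orientation-preserving elements. We first prove the following.

\begin{proposition} \label{thick}
  There is $0 < \eta \le 1/400$, depending only on $X$, and there are non-empty, connected, $\Gamma$-invariant open sets $T \subset T' \subset X$ such that:
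  \begin{enumerate}
  \item $T'$ contains the $5\eta$-neighbourhood of $T$;
  \item $d_\gamma \ge 10\eta$ on $T'$ for all $\gamma \in \Lambda \setminus \{1\}$;
  \item $\pi_1(T')$ is normally generated by loops of the form $\alpha \cdot g\alpha \cdots g^{m-1}\alpha$, where $g \in \Lambda$ has order $m$ with $2 \le m \le C_X V$, and $\alpha$ is a path in $T'$ of length at most $1$ from a point to its image under $g$.
  \end{enumerate}
\end{proposition}


\subsection{Flowing out of the thin part}

Call $t \in (0, \mu/2)$ {\em generic} if $2t$ is not one of the numbers $\ell_\gamma$, $\gamma \in \Lambda$. Given a generic $t$, put $t_\gamma = t$ if $\gamma$ has finite order and $t_\gamma = 2t$ otherwise, and let
\[
S(x) = \{ \gamma \in \Lambda \setminus \{1\} :\: d_\gamma(x) \le t_\gamma \}.
\]
Let $\F_t$ be the family consisting of the fixed sets of the non-trivial elliptic elements of $\Lambda$ and the axes of the hyperbolic elements with $\ell_\gamma < 2t$. It is a locally finite family of totally geodesic subspaces. The fixed sets have codimension at least $2$ because $\Lambda$ preserves orientation, and the axes have codimension at least $3$ because $\dim X \ge 4$.

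Let $F$ be either $X$ or a member of $\F_t$ of codimension $2$. We denote by $\Lambda_F$ its pointwise stabiliser in $\Lambda$. This group is trivial in the first case and is a finite cyclic group of rotations about $F$ in the second. Let $F_t^\circ$ be the complement in $F$ of all members of $\F_t$ other than $F$, and let
\[
T_t(F) = \{ x \in F :\: S(x) \subset \Lambda_F \}.
\]
This is an open subset of $F_t^\circ$.

\begin{lemma} \label{flow}
  There is a continuous semi-flow on $F_t^\circ$ which preserves $T_t(F)$ and carries every compact subset of $F_t^\circ$ into $T_t(F)$ in finite time.
\end{lemma}

\begin{proof}
  Let $x \in F_t^\circ \setminus T_t(F)$. We claim that there is $p \in F$ with $d_\gamma(p) < d_\gamma(x)$ for all $\gamma \in S(x) \setminus \Lambda_F$. Note that none of these $\gamma$ fixes $x$. We apply Lemma \ref{margulis} to the group $E$ generated by $S(x)$, which contains $\Lambda_F$.

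  If $E$ is finite, we take for $p$ a fixed point of $E$. If $E$ preserves the horospheres centred at $\xi$, then each $d_\gamma$ with $\gamma \in E$ tends to $0$ along the ray from $x$ to $\xi$, and we take $p$ far out on this ray.

  Suppose that $E$ is infinite and preserves a geodesic $A$. If $S(x)$ contains a hyperbolic element, then $A \in \F_t$. Otherwise $S(x)$ contains two elliptic elements which act on $A$ as reflections with different centres. Their product is hyperbolic with axis $A$ and moves $x$ by at most $2t$, so again $A \in \F_t$. Hence $x \notin A$. We take for $p$ the projection of $x$ to $A$, and the strict inequalities follow from negative curvature. In all three cases $p$ is fixed by $\Lambda_F$, so $p \in F$ and the claim is proven.

  By convexity, every $d_\gamma$ with $\gamma \in S(x) \setminus \Lambda_F$ has positive derivative at $x$ in the direction pointing away from $p$. This condition on a tangent vector to $F$ is convex. It is also open, since $S(x') \subset S(x)$ for $x'$ near $x$. Let $N$ be the stabiliser of $F$ in $\Lambda$. The group $N/\Lambda_F$ acts freely and properly on $F_t^\circ$. So a partition of unity gives a smooth $N$-invariant vector field on $F_t^\circ$ along which each $d_\gamma$ with $\gamma \notin \Lambda_F$ has positive derivative wherever $d_\gamma \le t_\gamma$.

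  A compact subset of $F_t^\circ$ is contained, for some $a > 0$, in the closed set
  \[
  Z = \{ x \in F :\: d_\gamma(x) \ge \min(\ell_\gamma + a, t_\gamma) \text{ for all } \gamma \in \Lambda \setminus \Lambda_F \}.
  \]
  We have $Z \subset F_t^\circ$, and forward trajectories cannot leave $Z$. In $\Lambda \bs X$, the unit balls around the images of points of $Z$ have volume bounded below, so these images form a bounded set. As $\F_t$ is locally finite, it follows that $N \bs Z$ is compact. Hence the flow is defined on $Z$ for all positive times. Moreover there is $b > 0$ such that the derivative of $d_\gamma$ at $x$ is at least $b$ whenever $x \in Z$ and $\gamma \in S(x) \setminus \Lambda_F$. Once the inequality $d_\gamma > t_\gamma$ holds on a trajectory it continues to hold. So the flow preserves $T_t(F)$, and it carries $Z$ into $T_t(F)$ at any time greater than $2t/b$.
\end{proof}


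\subsection{Tubes around the singular locus}

Put $\theta = \mu/(25k)$. Let $F$ be a fixed set of codimension $2$ and $\pi : X \to F$ the nearest-point projection. Let $m = |\Lambda_F|$, and let $g \in \Lambda_F$ be a rotation of angle $2\pi/m$.

\begin{lemma} \label{tube}
  Suppose that $z \in F$ satisfies $d_\gamma(z) > \mu/4$ for all $\gamma \in \Lambda \setminus \Lambda_F$, and let
  \[
  U = \{ x \in X :\: d_g(x) \le \theta,\ d_X(\pi(x), z) \le \mu/16 \}.
  \]
  If $\gamma \in \Lambda$ and $x, x' \in U$ satisfy $d_X(\gamma x, x') \le \theta$, then $\gamma \in \Lambda_F$. Moreover $m \le C_X V$, and the boundary of the disc $U \cap \pi^{-1}(z)$ has length at most $m$.
\end{lemma}

\begin{proof}
  Suppose first that $m \le k$. Then $d_g(x) \ge 2\sin(\pi/m)\, d_X(x, F) \ge (4/k)\, d_X(x, F)$, so $U \subset B(z, \mu/16 + k\theta/4)$. Hence $d_\gamma(z) \le \mu/8 + k\theta/2 + \theta < \mu/4$, and $\gamma \in \Lambda_F$.

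  Suppose now that $m > k$, so that $\Fix(g^k) = F$. The element $g' = \gamma g \gamma^{-1}$ moves $x'$ by at most $3\theta$. By Lemma \ref{margulis}, $(g')^k$ commutes with $g^k$, so it preserves $F$ and commutes with the $1$-Lipschitz map $\pi$. It therefore moves $z$ by at most $3k\theta + \mu/8 < \mu/4$, and is a non-trivial element of $\Lambda_F$. So $\gamma F = \Fix((g')^k) = F$. Now $\gamma$ commutes with $\pi$ as well, whence $d_\gamma(z) \le \theta + \mu/8$ and $\gamma \in \Lambda_F$.

  The fibres of $\pi$ are totally geodesic planes, of curvature $-1$ in the real case and $-4$ in the complex case. The radius $s_0$ of the disc $U \cap \pi^{-1}(z)$ is given respectively by
  \[
  \sinh(s_0) = \frac{\sinh(\theta/2)}{\sin(\pi/m)}, \qquad \sinh(2s_0) = \frac{\sinh(\theta)}{\sin(\pi/m)}.
  \]
  Its perimeter is $2\pi\sinh(s_0)$, respectively $\pi\sinh(2s_0)$, which is at most $m$. At distance $s$ from $F$, the volume element of $X$ is $\cosh(s)^{\dim F}$ times the product of those of $F$ and of the fibre. Since $\dim F \ge 2$, integration gives $C_X \vol(U) \ge \sinh(s_0)^3$ in the real case and $C_X \vol(U) \ge \sinh(2s_0)^2$ in the complex case. In both cases $m^2 \le C_X \vol(U)$. By the first part $\Lambda_F \bs U$ embeds in $\Lambda \bs X$, so $\vol(U) \le 2mV$ and $m \le C_X V$.
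\end{proof}


\subsection{Proof of Proposition \ref{thick}}

Choose generic numbers $t_0 \in (\mu/4, \mu/2)$, $t \in (\theta/4, \theta/2)$ and $t' \in (\theta/40, \theta/20)$. Put $T = T_t(X)$, $T' = T_{t'}(X)$ and $\eta = \theta/400$. These sets are $\Gamma$-invariant because $\Lambda$ is normal in $\Gamma$. Assertion (2) is clear, and (1) follows from $\theta/4 - 10\eta > 2t'$. The sets $X_t^\circ$ and $X_{t'}^\circ$ are connected, being complements of locally finite unions of submanifolds of codimension at least $2$. So $T$ and $T'$ are non-empty and connected by Lemma \ref{flow}.

Consider a loop in $T'$. It bounds a singular disc in $X$. By transversality we may assume that this disc meets the members of $\F_{t'}$ in finitely many points, each lying in $F_{t_0}^\circ$ for some fixed set $F$ of codimension $2$. Removing small discs around these points leaves a singular planar surface in $X_{t'}^\circ$, bounded by the given loop and by small meridians.

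Take one of these meridians. By Lemma \ref{flow} at the scale $t_0$ we can slide it along $F_{t_0}^\circ$ until its centre $z$ lies in $T_{t_0}(F)$, and then Lemma \ref{tube} applies to $z$. On the disc $U \cap \pi^{-1}(z)$, every $\gamma \notin \Lambda_F$ has displacement greater than $\theta$. On its boundary circle, the non-trivial elements of $\Lambda_F$ have displacement at least $\theta$. Since $\theta > 2t'$, the punctured disc lies in $X_{t'}^\circ$ and the circle lies in $T'$. So we can expand the meridian to this circle, which has the form required in (3).

We now have a singular planar surface in $X_{t'}^\circ$ whose boundary curves all lie in $T'$. Lemma \ref{flow} pushes it into $T'$, and the boundary curves stay in $T'$ throughout. This proves (3). \qed


\subsection{Diagrams} \label{diagrams}

Remove the singular locus from the image of $T'$ in $M = \Gamma \bs X$, and choose a maximal $\eta$-separated subset of what remains. Let $P \subset T'$ be its preimage. Then $\Gamma$ acts freely on $P$, and every point of $T'$ is within $\eta$ of $P$. By Proposition \ref{thick}(2), an open ball of radius $\eta/2$ contains at most two points of $P$. It follows that the number of points of $P$ in a ball is bounded in terms of its radius and $X$, and that for all $r \ge 0$
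\begin{equation} \label{net_size}
  |\Gamma \bs P| \le C_X V, \qquad |\Gamma \bs \{ p \in P :\: \inj(p) \le r \}| \le C_X \vol(M_{\le r+1}).
\end{equation}

The {\em neighbours} of $p \in P$ are the points of $P \cap B(p, 5\eta)$. There are at most $D = D(X)$ of them. We list them as $p \cdot 1, p \cdot 2, \ldots$ in such a way that $(\gamma p) \cdot j = \gamma(p \cdot j)$ for $\gamma \in \Gamma$. For a word $w = j_1 \cdots j_l$ we write $p \cdot w = (\cdots(p \cdot j_1) \cdots) \cdot j_l$ when this is defined. A pair $(p, p')$ in $P$ is a {\em core edge} if $d_X(p, p') \le 3\eta$ and both points are within $\eta$ of $T$. If $\Gamma \ne \Lambda$, then each $\Gamma$-orbit in $P$ splits into two $\Lambda$-orbits, to which we give opposite signs.

Number the $\Gamma$-orbits in $P$ in any way. The resulting {\em diagram} of $M$ records whether $\Gamma = \Lambda$ and, for each orbit $\Gamma p$, the following.
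\begin{itemize}
\item The {\em local data}: the number of neighbours of $p$; the triples $(j, j', j'')$ with $(p \cdot j) \cdot j' = p \cdot j''$; the $j$ for which $(p, p \cdot j)$ is a core edge; and, if $\Gamma \ne \Lambda$, the $j$ for which $p$ and $p \cdot j$ have the same sign.

\item The {\em targets}: for each $j$, the number of the orbit of $p \cdot j$.

\item The {\em torsion data}: the pairs $(w, m)$ such that $w$ has length at most $\lceil 1/\eta \rceil$ and $p \cdot w = gp$ for some $g \in \Lambda$ of order $m$, with $m$ in the range given by Proposition \ref{thick}(3).
\end{itemize}
For a single orbit there are at most $C_X$ possibilities for the local data. When $V \ge 2$ there are at most $V^{C_X}$ possibilities for its targets and torsion data. The torsion data is empty if $\inj(p) > 3$.

\begin{proposition} \label{diagram_determines}
  At most $C_X V$ elements of $\M_X(V)$ admit a given diagram.
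\end{proposition}

\begin{proof}
  Let $K$ be the $2$-complex with vertex set $P$, an edge for each ordered pair of neighbours, and a triangle for each ordered triple of mutual neighbours. Let $K_0$ be the subgraph formed by the core edges. Both are connected, because $T'$ and $T$ are, and $\Lambda$ acts freely on both. The diagram determines the pair $(\Lambda \bs K, \Lambda \bs K_0)$.

  Each pair $(w, m)$ in the torsion data defines loops $w^m$ in $\Lambda \bs K$, which lift to loops in $K$. Let $\Pi$ be the quotient of $\pi_1(\Lambda \bs K)$ by the normal closure of these loops, and let $\Pi_0$ be the image of $\pi_1(\Lambda \bs K_0)$ in $\Pi$. The group $\Pi_0$ depends only on the diagram, and the natural map $\Pi_0 \to \Lambda$ is onto. We show that it is injective. This amounts to showing that every loop in $K_0$ lies in the normal subgroup of $\pi_1(K)$ generated by the lifts of the loops $w^m$.

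  Given a path in $T'$, cut it into pieces of diameter at most $\eta$ and replace each cut point by a point of $P$ within distance $\eta$. This gives an edge path in $K$. The points of $P$ assigned to a set of diameter at most $\eta$ are mutual neighbours, so this procedure defines a homomorphism $\pi_1(T') \to \pi_1(K)$. The geodesic segment spanned by a core edge lies in $T'$, and the points of $P$ within $\eta$ of it are mutual neighbours. Hence every loop in $K_0$ is the image of a piecewise geodesic loop in $T'$. Finally, a loop $\alpha \cdot g\alpha \cdots g^{m-1}\alpha$ as in Proposition \ref{thick}(3) can be discretised $g$-equivariantly, with at most $\lceil 1/\eta \rceil$ steps along $\alpha$. Its image is then a lift of one of the loops $w^m$. Injectivity now follows from Proposition \ref{thick}(3).

  Thus the diagram determines the isomorphism type of $\Lambda$. By Mostow--Prasad rigidity it determines $\Lambda$ up to conjugacy in $\Isom(X)$. The normaliser of $\Lambda$ is a lattice, so by the Kazhdan--Margulis lower bound on covolumes it contains $\Lambda$ with index at most $C_X V$. Since $[\Gamma : \Lambda] \le 2$, this leaves at most $C_X V$ choices for $\Gamma$.
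\end{proof}


\section{Lunes and the relative neighbourhood graph} \label{s:lunes}

\subsection{Short paths}

For $\tau \ge 0$ and $x, y \in X$ at distance $r$, the {\em $\tau$-lune} of $x$ and $y$ is the set $B(x, r - \tau) \cap B(y, r - \tau)$. Its volume depends only on $r$ and $\tau$, and we denote it by $\mathcal L_\tau(r)$. For $\tau > 0$ and a discrete set $\Omega \subset X$, let $H_\tau(\Omega)$ be the graph in which two distinct points of $\Omega$ are adjacent when their $\tau$-lune contains no point of $\Omega$. The purpose of the margin $\tau$ is to give a deterministic bound on the length of paths.

\begin{lemma} \label{paths}
  Two points of $\Omega$ at distance $r \le j\tau$, where $j \ge 0$ is an integer, are joined in $H_\tau(\Omega)$ by a path with at most $2^j$ edges, each of length at most $r$.
\end{lemma}

\begin{proof}
  This is clear if $j = 0$, or if the points are equal or adjacent. Otherwise some point of $\Omega$ is within $r - \tau \le (j-1)\tau$ of both, and we conclude by induction on $j$.
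\end{proof}


\subsection{Volumes of lunes}

We have $\vol B(x, r) \sim \beta \cosh(r)^h$ as $r \to +\infty$, and the derivatives of the two sides are also equivalent. Here $\beta = \omega_{d-1}/(d-1)$ in the real case and $\beta = \pi^n/n!$ in the complex case.

\begin{lemma} \label{lune}
  For fixed $\tau \ge 0$ we have $\mathcal L_\tau(r) \sim \kappa\, e^{-h\tau} \cosh(r)^{h/2}$ as $r \to +\infty$, where
  \[
  \kappa = \frac{2^{(d+1)/2}\, \omega_{d-2}}{(d-1)^2} \ \text{ for } \HH^d, \qquad
  \kappa = \frac{2^{n-2}\, \omega_{2n-3}}{n^2} \int_{-\pi/2}^{\pi/2} \cos(\phi)^{n-2} d\phi \ \text{ for } \HH_\CC^n.
  \]
  In particular $\rho(X) = \beta/\kappa^2$, which gives \eqref{rho_values}.
\end{lemma}

\begin{proof}
  Write the points of $X$ as $z = (z_0, z_1, w)$ with $z_0 > 0$ and $z_0^2 - |z_1|^2 - |w|^2 = 1$, where $(z_1, w)$ lies in $\RR \times \RR^{d-1}$ or in $\CC \times \CC^{n-1}$. The volume element is $z_0^{-1} dz_1\, dw$ in the real case and $dz_1\, dw$ in the complex case, where $dz_1$ and $dw$ are Lebesgue measures. After integrating over the direction of $w$ it becomes, respectively,
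  \[
  \omega_{d-2}\, |w|^{d-3}\, dz_0\, dz_1, \qquad \omega_{2n-3}\, |w|^{2n-4}\, z_0\, dz_0\, dz_1.
  \]
  Put $c = \cosh(r)$ and $s = \sinh(r)$, and take $x = (1, 0, 0)$ and $y = (c, s, 0)$. We use the coordinates $a = z_0/c$ and $b = (cz_0 - sz_1)/c$, so that $\cosh d_X(z, x) = ca$ and $\cosh d_X(z, y) = c|b|$. Then
  \[
  dz_0\, dz_1 = c\,(c/s)^\iota\, da\, db, \qquad |w|^2 = \frac{c^2}{s^2} \left( 2ca \re(b) - a^2 - |b|^2 \right) - 1,
  \]
  with $\iota = 1$ in the real case and $\iota = 2$ in the complex case. The lune is the region where $a$ and $|b|$ are at most $\cosh(r - \tau)/c$, a quantity which tends to $e^{-\tau}$. Moreover the expression for $|w|^2$, divided by $c$, tends to $2a\re(b)$ uniformly on bounded sets. So $\mathcal L_\tau(r)/c^{h/2}$ converges to
  \[
  \omega_{d-2} \int (2ab)^{(d-3)/2}\, da\, db, \quad \text{respectively} \quad \omega_{2n-3} \int (2a\re(b))^{n-2}\, a\, da\, db,
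  \]
  the integrals being over $0 < a \le e^{-\tau}$, $|b| \le e^{-\tau}$, $\re(b) > 0$. Each equals $\kappa\, e^{-h\tau}$.
\end{proof}


\subsection{The density of edges}

Fix $o \in X$, and for $\lambda, \tau > 0$ put
\[
I(\lambda, \tau) = \frac{\lambda^2}2 \int_X \exp\left( -\lambda\, \mathcal L_\tau(d_X(o, y)) \right) dy.
\]
This is the mean number of edges of $H_\tau(\Omega)$ per unit volume when $\Omega$ is a Poisson process of intensity $\lambda$ on $X$.

\begin{proposition} \label{density}
  For every $\delta > 0$ there are $\lambda, \tau > 0$ with $I(\lambda, \tau) \le \rho(X) + \delta$.
\end{proposition}

\begin{proof}
  Fix $\tau > 0$, and take $\beta' > \beta$ and $0 < \kappa' < \kappa e^{-h\tau}$. Put $u = \cosh(r)^{h/2}$. For large $r$ we have $d\vol B(o, r) \le 2\beta' u\, du$ and $\mathcal L_\tau(r) \ge \kappa' u$. A bounded range of $r$ contributes $O(\lambda^2)$ to $I(\lambda, \tau)$. Therefore
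  \[
  I(\lambda, \tau) \le O(\lambda^2) + \lambda^2 \beta' \int_0^{+\infty} e^{-\lambda \kappa' u}\, u\, du = O(\lambda^2) + \frac{\beta'}{(\kappa')^2}.
  \]
  So $\limsup_{\lambda \to 0} I(\lambda, \tau) \le e^{2h\tau} \rho(X)$, and it suffices to take $\tau$ and then $\lambda$ small.
\end{proof}


\section{Counting orbifolds with a small thin part} \label{s:count}

This section contains the proof of Theorem \ref{Main_count}.

\subsection{Choice of parameters}

Fix $0 < \delta < 1$ and let $\lambda, \tau$ be given by Proposition \ref{density}. Choose $r > 0$ with $\exp(-\lambda \vol B(o, r)) \le \delta^2$, and put
\[
\ell = 2r + 2, \qquad L = 2^{\lceil \ell/\tau \rceil}, \qquad R_0 = r + (L+2)\ell, \qquad R = R_0 + 1, \qquad \eps = \delta^2.
\]
Choose $D'$ so that a Poisson variable of mean $\lambda \vol B(o, R_0)$ exceeds $D'$ with probability at most $\delta^2$. We write $C_\delta$ for constants which depend only on $X$ and $\delta$. The constants $C_X$ still do not depend on $\delta$.

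Let $M = \Gamma \bs X$ be an element of $\M_X(V)$ with $\vol(M_{\le R}) \le \eps V$, and let $P$ be the net constructed in \ref{diagrams}. We will number its orbits so that the resulting diagram has a short description.


\subsection{A sparse graph on the orbifold}

Let $\overline\Omega$ be a Poisson process of intensity $\lambda$ on $M$, and let $\Omega$ be its preimage in $X$. Let $H$ be the finite simple graph with vertex set $\overline\Omega$ whose edges are the images of those edges of $H_\tau(\Omega)$ which have length at most $\ell$ and whose endpoints both have injectivity radius greater than $\ell$.

If $\inj(u) > \ell$, then $B(u, \ell)$ embeds in $M$, so the restriction of $\Omega$ to this ball is a Poisson process. The ball contains the $\tau$-lune of $u$ and $y$ for every $y \in B(u, \ell)$. By the Mecke formula, the expected sum of the degrees of $H$ is therefore at most
\[
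\lambda \vol(M) \cdot \lambda \int_{B(o, \ell)} \exp\left( -\lambda\, \mathcal L_\tau(d_X(o, y)) \right) dy.
\]
So the expected number of edges of $H$ is at most $(\rho(X) + \delta)V$.

We say that $p \in P$, or its orbit, is {\em regular} if
\[
\inj(p) > R_0, \qquad \Omega \cap B(p, r) \ne \emptyset, \qquad |\Omega \cap B(p, R_0)| \le D'.
\]
When the first condition holds, each of the other two fails with probability at most $\delta^2$. By \eqref{net_size}, the expected number of irregular orbits is at most $C_X \delta^2 V$. Also, the expectation of $|\overline\Omega|$ is at most $\lambda V$. Since $(1+\delta)^{-1} + \delta/4 + \delta/4 < 1$, Markov's inequality gives a realisation of $\overline\Omega$ for which:
\begin{enumerate}
\item $H$ has at most $\sigma_\delta V$ edges, where $\sigma_\delta = (1+\delta)(\rho(X) + \delta)$;
\item $H$ has at most $4\lambda V/\delta$ vertices;
\item there are at most $C_X \delta V$ irregular orbits.
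\end{enumerate}
We fix such a realisation and number the vertices of $H$ arbitrarily.

Call $p \in P$ {\em attached} if $d_X(p, \Omega) \le r + 1$. For attached $p$, choose $\Gamma$-equivariantly a nearest point $\nu(p) \in \Omega$, and let $\overline\nu(p)$ be the corresponding vertex of $H$. An orbit attached to the image of $u \in \Omega$ has a representative in $B(u, r+1)$. So at most $C_\delta$ orbits are attached to any one vertex.

\begin{lemma} \label{decoding}
  Let $p \in P$ be regular and let $p'$ be a neighbour of $p$. Then $p$ and $p'$ are attached, and $\overline\nu(p)$ is joined to $\overline\nu(p')$ by a path in $H$ with at most $L$ edges, all of whose vertices have degree at most $D'$.
\end{lemma}

\begin{proof}
  We have $d_X(p, \Omega) \le r$ and $d_X(p, p') \le 1$. So both points are attached and $d_X(\nu(p), \nu(p')) \le \ell$. By Lemma \ref{paths}, $\nu(p)$ and $\nu(p')$ are joined in $H_\tau(\Omega)$ by a path with at most $L$ edges, each of length at most $\ell$. A vertex $u$ of this path is within $r + L\ell$ of $p$. Hence $\inj(u) > \ell$, so the path projects to a path in $H$. Also $B(u, \ell) \subset B(p, R_0)$, so the image of $u$ has degree at most $D'$.
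\end{proof}


\subsection{The proof of Theorem \ref{Main_count}}

Number the orbits in $P$ so that the attached ones come first, in non-decreasing order of $\overline\nu$. We count the diagrams that arise in this way as $M$ varies, by making the following choices in turn. We assume that $V$ is large.

\begin{itemize}
\item {\em The numbered graph $H$.} By (1) and (2), and the inequality $\sum_{j \le s} \binom Nj \le (eN/s)^s$ for $0 < s \le N$, there are at most $C_\delta^V V^{\sigma_\delta V}$ possibilities.

\item {\em The number of orbits, the number attached to each vertex of $H$, the set of regular orbits, and the local data of all orbits.} There are at most $C_\delta^V$ possibilities. Because of the way the orbits are numbered, these choices determine the map $\overline\nu$.

\item {\em The targets of the regular orbits.} Once $H$ and $\overline\nu$ are known, Lemma \ref{decoding} leaves at most $C_\delta (D'+1)^L$ possibilities for each target. This gives at most $C_\delta^V$ possibilities in all. Regular orbits have no torsion data, since $R_0 > 3$.

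\item {\em The targets and torsion data of the irregular orbits.} There are at most $V^{C_X}$ possibilities for each orbit. By (3) this gives at most $V^{C_X \delta V}$ possibilities in all.
\end{itemize}
These choices specify the whole diagram. By Proposition \ref{diagram_determines},
\[
\left| \left\{ M \in \M_X(V) :\: \vol(M_{\le R}) \le \eps V \right\} \right| \le C_\delta^V\, V^{(\sigma_\delta + C_X \delta)V}.
\]
Given $\sigma > \rho(X)$, we choose $\delta$ so that $\sigma_\delta + C_X \delta < \sigma$, and the theorem follows. \qed


\section{Lattices with large quotients} \label{s:lattices}

We prove Theorem \ref{Main_lattices} in three cases.

\subsection{Hyperbolic $4$-manifolds}

Kolpakov and Slavich \cite[\S 3]{KS} glue six ideal rectified $5$-cells into a connected, complete hyperbolic $4$-manifold of volume $4\pi^2/3$ with five totally geodesic boundary components. Its double is an arithmetic hyperbolic manifold $\Delta \bs \HH^4$ \cite[\S 4]{KS} of volume $8\pi^2/3$. The dual graph of the decomposition into two halves has two vertices and five edges. So $\Delta$ surjects onto the free group $Q$ of rank $4$, and
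\[
\frac{|\chi(Q)|}{\vol(\Delta \bs \HH^4)} = \frac 9{8\pi^2} = 0.1139\ldots > 0.1054\ldots = \frac{27}{256} = \rho(\HH^4).
\]


\subsection{Real hyperbolic orbifolds of dimension $5$ to $22$}

Equip $\ZZ^{d+1}$, with basis $e_0, \ldots, e_d$, with the form $x \cdot x = -x_0^2 + x_1^2 + \cdots + x_d^2$. Let $\Delta_d \subset \PO(d, 1)$ be the group of its automorphisms which preserve each sheet of the hyperboloid. It is an arithmetic lattice. We call $e \in \ZZ^{d+1}$ a {\em root} if $e \cdot e = 1$. The vectors $v = e_1$ and $u = e_0 + e_1 + e_2$ are roots, and $u \cdot v = 1$. Let $\Delta \subset \Delta_d$ be the subgroup which fixes the classes of $u$ and of $v$ modulo $2$.

\subsubsection{The quotient}

\begin{lemma} \label{free_product}
  If $d \ge 6$, then $\Delta$ surjects onto $\ZZ/2 * \ZZ/2 * \ZZ/2$, which has $\chi = -1/2$. If $d = 5$, it surjects onto $\ZZ/2 * (\ZZ/2 \times \ZZ/2)$, which has $\chi = -1/4$.
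\end{lemma}

\begin{proof}
  Let $W$ be the group generated by the reflections $s_e(x) = x - 2(x \cdot e)e$ in all roots. It acts trivially modulo $2$, and it is a normal subgroup of $\Delta$. The inner product of two roots is an integer, so two distinct mirrors are perpendicular or disjoint. Fix a chamber for $W$, and call a root {\em simple} if its mirror is a wall of this chamber.

  We use the following standard facts about reflection groups \cite{Vin}. The group $W$ is generated by the reflections in the simple roots, subject only to the relations that they are involutions and that those with perpendicular walls commute. Every root is $W$-equivalent to a simple root, and hence congruent to one modulo $2$. Finally $\Delta = W \rtimes A$, where $A$ is the stabiliser of the chamber in $\Delta$.

  Let $d \ge 6$, and let $a, b, c$ generate the three free factors. For a simple root $e$ put
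  \[
  \varphi(s_e) = \begin{cases}
    a & \text{if } e \equiv v \pmod 2, \\
    b & \text{if } e \equiv u \pmod 2, \\
    c & \text{if } e \not\equiv u, v \pmod 2 \text{ and } e \cdot u,\ e \cdot v \text{ are both odd}, \\
    1 & \text{otherwise.}
  \end{cases}
  \]
  Two roots sent to different elements of $\{a, b, c\}$ have odd inner product, so they are not perpendicular. Hence $\varphi$ defines a homomorphism on $W$. It is invariant under conjugation by $A$, so it extends to $\Delta$ by $\varphi(A) = 1$. The roots $v$, $u$ and $2e_0 + e_1 + e_3 + e_4 + e_5 + e_6$ show that $a$, $b$ and $c$ are in the image.

  For $d = 5$ we let $b$ and $c$ commute, and we drop the condition on $e \cdot u$ in the third line. A root sent to $a$ still has odd inner product with those sent to $b$ or $c$, so the same argument applies. The root $e_0 + e_1 + e_3$ shows that $c$ is in the image.
\end{proof}

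\subsubsection{The covolume}

The residue of $x \cdot x$ modulo $4$ depends only on $x$ modulo $2$. For a diagonal form with coefficients $\pm 1$ in $N$ variables, each residue is taken by at most $2^{N-2} + 2^{N/2-1}$ classes modulo $2$. This follows by expanding in the characters of $\ZZ/4$, since $|1 \pm i| = \sqrt 2$.

The orbit of the class of $v$ consists of classes with $x \cdot x \equiv 1 \pmod 4$. Under its stabiliser, the orbit of the class of $u$ consists of classes for which $x_1$ is odd and the other $d$ coordinates have norm $0$ modulo $4$. Therefore
\[
[\Delta_d : \Delta] \le J_d := \left( 2^{d-1} + 2^{(d-1)/2} \right) \left( 2^{d-2} + 2^{(d-2)/2} \right).
\]

The covolume of $\Delta_d$ was computed by Ratcliffe and Tschantz \cite{RT} from Siegel's formula. Put $m = \lfloor d/2 \rfloor$ and $P_m = \prod_{j=1}^m |B_{2j}|/(2j)$, where the $B_{2j}$ are the Bernoulli numbers. Their result can be written as
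\[
\vol(\Delta_d \bs \HH^d) = P_m \cdot \begin{cases}
  (2^m \pm 1)\, \pi^m/(2m-1)!! & \text{if } d \text{ is even}, \\
  (1 - 2^{-m-1})(1 \pm 2^{-m})\, \zeta(m+1) & \text{if } d \equiv 1 \pmod 4, \\
  1 - 3^{-m-1} + 5^{-m-1} - \cdots & \text{if } d \equiv 3 \pmod 4,
\end{cases}
\]
with signs depending on $d$ modulo $8$. So this covolume is at most $v_d$, where $v_d = (2^m + 1)\pi^m P_m/(2m-1)!!$ for even $d$ and $v_d = 2P_m$ for odd $d$. It follows that
\[
\rho(\HH^d) \vol(\Delta \bs \HH^d) \le E_d := \rho(\HH^d)\, J_d\, v_d.
\]
Evaluating these closed formulas and rounding up gives the following upper bounds for $E_d$.
\[
\begin{array}{c|l||c|l||c|l}
  d & E_d \le & d & E_d \le & d & E_d \le \\ \hline
  5  & 2.1 \cdot 10^{-2} & 11 & 7.7 \cdot 10^{-7} & 17 & 7.8 \cdot 10^{-7} \\
  6  & 1.7 \cdot 10^{-3} & 12 & 1.5 \cdot 10^{-7} & 18 & 2.0 \cdot 10^{-6} \\
  7  & 4.4 \cdot 10^{-4} & 13 & 1.6 \cdot 10^{-7} & 19 & 3.3 \cdot 10^{-5} \\
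  8  & 3.7 \cdot 10^{-5} & 14 & 6.2 \cdot 10^{-8} & 20 & 2.4 \cdot 10^{-4} \\
  9  & 1.3 \cdot 10^{-5} & 15 & 1.5 \cdot 10^{-7} & 21 & 1.3 \cdot 10^{-2} \\
  10 & 1.4 \cdot 10^{-6} & 16 & 1.4 \cdot 10^{-7} & 22 & 0.32
\end{array}
\]
In the tightest case we have $\rho(\HH^{22}) < 2.09 \cdot 10^{-3}$, $J_{22} < 2.21 \cdot 10^{12}$ and $v_{22} < 6.77 \cdot 10^{-11}$. Thus $E_5 < 1/4$ and $E_d < 1/2$ for $6 \le d \le 22$. Together with Lemma \ref{free_product}, this proves Theorem \ref{Main_lattices} in these dimensions.


\subsection{Complex hyperbolic orbifolds}

Let $\alpha_1, \ldots, \alpha_{n+3} \in (0, 1)$ have sum $2$. Assume that no subfamily has sum $1$, and that all the numbers $k_{ij} = (1 - \alpha_i - \alpha_j)^{-1}$, $i \ne j$, are positive integers. Deligne and Mostow \cite{DM} (see also \cite{Thu}) construct a uniform lattice $\Delta \subset \PU(n, 1)$ such that the regular locus of $\Delta \bs \HH_\CC^n$ is the moduli space $M_{0, n+3}$ of $n+3$ distinct labelled points on the Riemann sphere. The singular locus is the union of the divisors where two points $i, j$ collide, and the cone angle along such a divisor is $2\pi/k_{ij}$. Consequently $\Delta$ is the quotient of $\pi_1(M_{0, n+3})$ by the normal closure of the $k_{ij}$-th powers of the meridians of these divisors.

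We have $\vol(\Delta \bs \HH_\CC^n) = \frac{\pi^n}{(n+1)!} |\chi(\Delta)|$, and by \cite{McM}
\begin{equation} \label{euler}
  \chi(\Delta) = \sum_{\mathcal P} (-1)^{|\mathcal P| + 1} (|\mathcal P| - 3)! \prod_{B \in \mathcal P} \max\Big( 0,\, 1 - \sum_{i \in B} \alpha_i \Big)^{|B| - 1},
\end{equation}
where $\mathcal P$ runs over the partitions of $\{1, \ldots, n+3\}$ into at least three blocks.

Suppose that four of the weights are equal, and let $p$ be the common value of $k_{ij}$ for pairs among them. Forgetting the other points gives a fibration $M_{0, n+3} \to M_{0, 4} = \CC \setminus \{0, 1\}$ with connected fibres, which is onto on fundamental groups. It sends the meridian for $\{i, j\}$ to a simple loop around $0$, $1$ or $\infty$ if both points are retained, and to a trivial loop otherwise. So $\Delta$ surjects onto the $(p, p, p)$ triangle group $Q$, which has $\chi(Q) = 3/p - 1$. We apply this to two families of weights, both of which give arithmetic lattices \cite{DM}.

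For $n = 2$ take $\alpha = (2, 2, 2, 2, 2)/5$, so that $p = 5$. Grouping the terms of \eqref{euler} by the number of blocks gives $\chi(\Delta) = 2 - \frac{10}5 + \frac{15}{25} = \frac 3 5$. The covolume is $\pi^2/10$, and
\[
\frac{|\chi(Q)|}{\vol(\Delta \bs \HH_\CC^2)} = \frac 4{\pi^2} > \frac 2{\pi^2} = \rho(\HH_\CC^2).
\]

For $n = 3$ take $\alpha = (1, 3, 3, 3, 3, 3)/8$, so that $k_{ij} \in \{2, 4\}$ and $p = 4$. Here $\chi(\Delta) = -6 + 10 - \frac{155}{32} + \frac{75}{128} = -\frac{33}{128}$. The covolume is $11\pi^3/1024$, and
\[
\frac{|\chi(Q)|}{\vol(\Delta \bs \HH_\CC^3)} = \frac{256}{11\pi^3} > \frac{27}{128\pi} = \rho(\HH_\CC^3).
\]
This completes the proof of Theorem \ref{Main_lattices}. \qed


\end{document}
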